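\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bT}{\mathbf T}
\newcommand{\bN}{\mathbf N}
\newcommand{\vs}{\varsigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\km}{k_{\max}}

\title[Blow-up rates and generic singularities of immersed CSF]{Blow-up Rates and Generic Singularities of Immersed Curve Shortening Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that under Curve Shortening flow the curvature of every closed immersed plane curve blows up at most polynomially, with an exponent controlled by the number of self-intersections. Every Type~II singularity, of any multiplicity, either contains a tip with curvature $\sqrt{\log|\log(T-t)|/(T-t)}$, or has all of its tips blowing up at rates $(T-t)^{-n/(n+1)}$ with integers $n\geq2$. Each of these rates occurs.

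As an application, we determine the first singularities of a generic immersed plane curve: they are round points or simple cusps with the $\log\log$ rate. No convexity or symmetry is assumed.
\end{abstract}
\maketitle

\section{Introduction}
Let $\gamma:S^1\times[0,T)\to\R^2$ be a maximal smooth immersed solution of the Curve Shortening flow (CSF)
\[
\gamma_t=\gamma_{ss}.
\]
We ask how fast the curvature can blow up as $t\to T$, and which singularities survive a perturbation of the initial curve.

\subsection{Background}
Embedded curves shrink to round points \cite{GH,Gr87}. For immersed curves, the blow-up models are the Abresch--Langer shrinkers \cite{AL,Hu} and the Grim Reaper \cite{Al,An91b}. Oaks \cite{Oa} showed that self-intersections must approach each singular point.

Sun \cite{Su} excluded Type~II singularities for space curves with a one-to-one convex projection, by studying tangent flows that are lines of multiplicity two. He deduced that every closed curve can be perturbed, using two extra dimensions, to one that shrinks to a round point. He also pointed out that no such statement holds within the plane, where the collapse of the inner loop of a cardioid is stable. So the planar analog of Huisken's generic singularity conjecture has to say \emph{which} Type~II singularities are generic. Baldauf and Sun \cite{BS} removed the non-round Type~I singularities by a piecewise flow, leaving all Type~II singularities in place.

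Blow-up rates have been available for special curves. Angenent \cite{An91b} studied locally convex curves, and Angenent and Vel\'azquez \cite{AV} obtained the $\log\log$ rate for a class of symmetric cardioid-like curves. For symmetric figure-eights see \cite{Gr89,CS}. Angenent et al.\ \cite{A+} constructed singularities that absorb two or three self-intersections, and analyzed them formally by heat polynomials. For general curves, Angenent, Sesum and Sun \cite{ASS} recently proved that the limit curve at time $T$ traces no arc twice. We know of no earlier upper bound on the blow-up rate that holds for all immersed curves.

\subsection{Notation}
We write $\bT=(\cos\theta,\sin\theta)$ for the unit tangent, $\bN$ for its rotation by $\pi/2$, $k=\theta_s$, and $\km(t)=\max|k(\cdot,t)|$. The singularity is of \emph{Type~I} if $(T-t)\km^2$ is bounded, and of \emph{Type~II} otherwise. We write $f\sim g$ if $f/g\to1$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to constants.

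We may assume that $\gamma$ is not a multiple cover. A \emph{crossing} is an unordered pair of distinct parameters with the same image. By \cite{An91a}, the number of crossings is finite for $t>0$, does not increase, and drops at each self-tangency. Throughout, $N$ is its value for $t$ near $T$.

We show in \S\ref{s:structure} that at a Type~II singularity the curvature concentrates in finitely many \emph{singular clusters}. A singular cluster is an arc near a point $z$, or the whole curve. It consists of $m\geq2$ graphs over one line through $z$, called \emph{sheets}, and its tangent flow is this line with \emph{multiplicity} $m$. Consecutive sheets meet at \emph{tips}, where the tangent is perpendicular to the line. The tips converge to $z$, and $\km$ is asymptotic to the largest curvature at a tip.

\subsection{Main results}
\begin{thm}[Polynomial blow-up]\label{t:bound}
Suppose that $\gamma$ develops a Type~II singularity. For every $\ep>0$ there is $C$ such that
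\[
\km(t)\leq C(T-t)^{-\frac N2-\ep},\qquad
\int_t^T\km\,dt'\leq C(T-t)^{\frac1{N+1}-\ep}.
\]
\end{thm}

\begin{thm}[The two kinds of Type~II singularities]\label{t:rates}
Every singular cluster is of one of the following two kinds.
\begin{itemize}
\item[(L)] The tip closest to $z$ has distance and curvature
\[
|\gamma-z|\sim2\sqrt{(T-t)\log|\log(T-t)|},\qquad
|k|\sim\sqrt{\frac{\log|\log(T-t)|}{T-t}}.
\]
\item[(P)] For each tip there are an integer $2\leq n\leq N$ and $\lambda>0$ such that, at this tip,
\[
|\gamma-z|\sim\lambda(T-t)^{\frac1{n+1}},\qquad
|k|\sim\frac{\lambda}{n+1}(T-t)^{-\frac n{n+1}}.
\]
\end{itemize}
\end{thm}

In multiplicity two the rate is determined by topology.

\begin{cor}\label{c:two}
Suppose that a singular cluster has multiplicity two, and that exactly $n$ of its crossings converge to $z$. Then $n\geq1$. If $n=1$, every tip has the rate in \textup{(L)}. If $n\geq2$, every tip has the rate in \textup{(P)} with this $n$.
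\end{cor}

\subsection{Applications}
\begin{defi}
A \emph{simple cusp} is a singular cluster of multiplicity two and kind (L) that is not the whole curve. It has one tip and absorbs one crossing.
\end{defi}

\begin{thm}[Generic singularities]\label{t:generic}
There is a dense $G_\delta$ set of initial curves, in the space of smooth immersions $S^1\to\R^2$ with the $C^\infty$ topology, for which one of the following holds.
\begin{itemize}
\item[(a)] The curve becomes embedded and shrinks to a round point.
\item[(b)] The singularities at time $T$ are finitely many simple cusps, and
\[
\km(t)\sim\sqrt{\frac{\log|\log(T-t)|}{T-t}}.
\]
\end{itemize}
\end{thm}

The next result proves the existence conjecture of \cite[\S5.2]{A+}, which was known for $n\leq3$. It shows that the exponent $\frac1{N+1}$ in Theorem~\ref{t:bound} is optimal for every $N$.

\begin{thm}[Every rate occurs]\label{t:exist}
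For each $n\geq1$ there is a CSF, symmetric in both coordinate axes and consisting of two graphs over the $x$-axis, that keeps exactly $n$ crossings while shrinking to a point with multiplicity two.
\end{thm}

\begin{rmk}
We do not determine the exact rates of the other tips in a cluster of kind (L) with $m\geq3$. Only such tips could exceed the pointwise rate $(T-t)^{-N/(N+1)-\ep}$. We do not expect the pointwise exponent $N/2$ to be optimal for $N\geq2$.
\end{rmk}

\subsection{Strategy of our proof}
As in \cite{Su}, the central quantity is the vertical difference $D$ between two sheets. A tip moves so quickly that $D$ hardly changes ahead of it. Thus the width of the Grim Reaper at position $x$ is the value that $D$ had there much earlier, when the flow was still nearly flat. This reduces blow-up rates to the order of vanishing of $D$.

The equation for $D$ holds only between tips, where the boundary values are not under control. However, $D$ has at most $N$ zeros, and we prove a Harnack inequality for such solutions. It is a quantitative counterpart of the backward uniqueness theorem \cite[Theorem~3.1]{ASS}, and its proof does not use analyticity. It leads to Theorem~\ref{t:bound}.

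For Theorem~\ref{t:rates} we apply the familiar alternative between neutral and decaying modes (see \cite{FK}) to a primitive of the rescaled velocity. This function solves the heat equation on the whole curve, tips included. In the neutral case, the first integral of Abresch and Langer gives an approximate ODE system for the slopes of the sheets.

For Theorem~\ref{t:generic} we observe that at any Type~II singularity other than a simple cusp, two loops collapse at the same moment. We show by a linear argument that this cannot happen on an open set of initial curves.

\subsection{Outline of the paper}
In \S\ref{s:structure} we describe singular clusters, and in \S\ref{s:harnack} we prove the Harnack inequality. Theorem~\ref{t:bound} is proved in \S\ref{s:bound}, Theorem~\ref{t:rates} and Corollary~\ref{c:two} in \S\ref{s:rates}, Theorem~\ref{t:generic} in \S\ref{s:generic}, and Theorem~\ref{t:exist} in \S\ref{s:exist}.

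\section{Geometry of singular clusters}\label{s:structure}
In \S\S\ref{s:structure}--\ref{s:rates} we shift time so that $T=0$. ``Late'' means close to $0$.

\subsection{Known results}
We call $f$ \emph{caloric} if $f_t=f_{ss}$, and $V$ a \emph{Jacobi field} if $V_t=V_{ss}+k^2V$. The functions $e\cdot\gamma$, $|\gamma-z|^2+2t$ and $\theta$ are caloric. The $s$-derivative of a caloric function is a Jacobi field. Conversely, $V\,ds+V_s\,dt$ is a closed form for a Jacobi field $V$, and its primitives are caloric.

We use three standard facts.
\begin{itemize}
\item \emph{Sturm's theorem} \cite{An88}. A nontrivial solution of a linear parabolic equation, on a circle or on an arc where it does not vanish at the endpoints, has finitely many zeros. Their number does not increase, and it drops at each multiple zero.
\item The total curvature $\int|k|\,ds$ does not increase \cite{Al}.
\item \emph{White's theorem} \cite{Wh}. A smooth proper flow whose Gaussian density ratios are close to one has interior curvature bounds.
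\end{itemize}

Let the origin be a limit point of the flow as $t\to0$. Put $-2t=e^{-2\tau}$ and $\Gamma=e^\tau\gamma$. Let $\sigma$ and $\hat k$ be the arc-length and curvature of $\Gamma$, and set
\[
p=-\Gamma\cdot\bN,\qquad q=\Gamma\cdot\bT,\qquad\phi=\hat k-p,\qquad d\mu=e^{-|\Gamma|^2/2}d\sigma .
\]
Then $\phi$ is the normal velocity of $\Gamma$, and
\begin{equation}\label{e:pq}
p_\sigma=\hat kq,\qquad q_\sigma=1-\hat kp,\qquad
\big(pe^{-|\Gamma|^2/2}\big)_\sigma=\phi q\,e^{-|\Gamma|^2/2}.
\end{equation}
Huisken's formula \cite{Hu} gives $\iint\phi^2d\mu\,d\tau<\infty$. It also shows that $\int f\,d\mu$ does not increase if $f\geq0$ and $f_t\leq f_{ss}$.

\subsection{Clusters and their blow-ups}
Let $f=|\gamma|^2+2t$. (Critical points of the distance are used in a similar way for ancient flows in \cite{CSSZ}.) Unless $\gamma$ is a circle, the critical points of $f$ are nondegenerate at late times and follow finitely many paths. The maxima decrease and the minima increase, and their limits are nonnegative.

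Fix $R>0$ with $R^2$ below all the positive limits. A \emph{cluster} is a component of $\{f<R^2\}$, followed through late times. We are free to decrease $R$. In a cluster, $f$ is negative at the minima and positive at the maxima, and all these values tend to $0$.

Let $m$ be the number of minima. The maxima divide the cluster into $m$ \emph{sheets}. The arcs between consecutive minima are \emph{hairpins}, and they shrink to the origin. If the cluster is the whole curve, we call it \emph{closed}, and it has $m$ hairpins. Otherwise it has $m-1$ hairpins and two \emph{ends}.

\begin{lem}\label{l:blowup}
One of the following holds.
\begin{itemize}
\item[(i)] The curve shrinks to the origin, is locally convex at late times, and has a Type~I singularity.
\item[(ii)] Every sequence $\tau_l\to\infty$ has a subsequence along which each sheet of $\Gamma(\cdot,\tau_l+\cdot)$ converges locally smoothly to a stationary line through the origin. At the maxima of $f$ we have $|\Gamma|\to\infty$.
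\end{itemize}
\end{lem}
\begin{proof}
Along a subsequence, $\int\phi^2d\mu\to0$ at time $\tau_l+s$ for almost every $s$. The minima lie in the unit disc. So for such $s$ the arcs through them subconverge in $C^1_{loc}$ to complete solutions of $\hat k=p$. By \eqref{e:pq}, each limit is a line through the origin or a bounded curve with curvature bounded away from zero. In the latter case, the bound on total curvature forces the whole curve to converge to a closed shrinker. Up to rotation, only finitely many closed shrinkers obey this bound \cite{AL}.

Take any $K$ such that they all lie in $B_{K-1}$. If $\tau$ is large and $\Gamma(\tau)\subset B_K$, then $\Gamma(\tau+s)\subset B_{Ke^s}$. By the previous paragraph and continuous dependence, $\Gamma(\tau+s)$ is smoothly close to a closed shrinker for $1\leq s\leq2$. Induction then gives (i).

Otherwise only lines occur. Then $|\Gamma|\to\infty$ at the maxima for almost every $s$, and locally uniformly in $s$ because the maxima of $f$ decrease. Thus each sheet is a proper flow in larger and larger discs, and is close to a line at an arbitrarily early time. White's theorem gives smooth convergence, and the limit has $\phi=0$.
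\end{proof}

Until the end of \S\ref{s:rates} we assume that (i) fails. By White's theorem, a cluster with $m=1$ has bounded curvature near the origin. We call a cluster \emph{singular} if $m\geq2$, and we fix one.

\begin{lem}\label{l:zeros}
The $m$ lines in a blow-up limit coincide, and each hairpin leaves and returns along the same ray. If $e$ is not perpendicular to some limit line, then exactly $m$ zeros of $e\cdot\gamma$ in the cluster converge to the origin. The other zeros stay away from it.
\end{lem}
\begin{proof}
Let $\ell_l=e^{-\tau_l}$, and let $e$ be perpendicular to none of the limit lines. Compare with shrinking circles starting at time $-\eta\ell_l^2$, with $\eta$ small. This shows that
\begin{equation}\label{e:circle}
\text{for }t\geq-\ell_l^2,\text{ the cluster meets }\partial B_{\ell_l}\text{ within }o(\ell_l)\text{ of the lines.}
\end{equation}
So no zero of $e\cdot\gamma$ crosses this circle after time $-\ell_l^2$. At that time there are exactly $m$ zeros inside, one on each sheet. Since the zeros follow finitely many paths at late times, the count follows.

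In particular, $e\cdot\gamma$ has the same sign on the two rays of a hairpin. As this holds for almost every $e$, the rays are equal.
\end{proof}

Each hairpin carries total curvature at least $\pi-o(1)$. Hence there are finitely many singular clusters, over all points of the plane, and the curvature is bounded elsewhere.

\subsection{The axis of a cluster}
\begin{lem}\label{l:convex}
A closed singular cluster is not locally convex at late times.
\end{lem}
\begin{proof}
Suppose $k>0$. The support function decreases to zero, so $p>0$. The critical values of $e\cdot\gamma$ tend monotonically to zero, so they alternate in sign. By Lemma~\ref{l:zeros}, the total turning is therefore $m\pi$.

Let $\theta_i$ be the angle at the $i$-th minimum, and let $h$ be the largest value of $|\Gamma|$ at a minimum. Then $0<h\to0$. Write $\theta_{i+1}-\theta_i=\pi+\alpha_i$, so that $\alpha_i\to0$ and $\sum\alpha_i=0$. Let $\theta^*$ be the angle at the maximum between them, where $p=\rho\to\infty$. Since $p_{\theta\theta}+p>0$, we have $p\geq\rho\cos(\theta-\theta^*)$ for $|\theta-\theta^*|\leq\pi$. Hence $\alpha_i\geq-o(h)$, and so $\alpha_i=o(h)$ for all $i$.

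Rotate so that $\theta_i\in\pi\mathbb Z+o(h)$. On the $i$-th hairpin, $\Gamma\cdot\bN(\theta_i)$ and $\Gamma\cdot\bN(\theta_{i+1})$ attain their minima at the endpoints, so both are at least $-h$. Therefore
\[
|y|\leq h+o(h)(1+|x|)\quad\text{on }\Gamma(\tau).
\]
The sheet at distance $h$ from the origin is a convex or concave graph. So on this sheet $|y|/h\to1$ locally uniformly.

Now run the unrescaled flow from $\Gamma(\tau)$, and let $t'$ be the elapsed time. The maximum principle gives $|y|/h\leq1+o(1)(1+|\gamma|^2+2t')$. On our sheet, $y/h$ thus converges to a bounded solution of the heat equation with initial value $\pm1$, which is constant. It follows that $h(\tau+1)\geq(e-o(1))h(\tau)$. This contradicts $h\to0$.
\end{proof}

\begin{lem}\label{l:axis}
The limit line does not depend on the sequence.
\end{lem}
\begin{proof}
Suppose that an end has two limit directions $v\neq v'$. Choose $e$ with $e\cdot v>0>e\cdot v'$. The last of the $m$ zeros in Lemma~\ref{l:zeros} is simple at late times, so $e\cdot\bT$ has a fixed sign there. This is a contradiction.

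Suppose that a closed cluster has two limit lines. Then every $e\cdot\gamma$ eventually has $m$ zeros, and hence $m$ critical points. Having exactly $m$ nondegenerate critical points is an open condition on $e$. By compactness and Sturm's theorem, it holds for all unit vectors $e$ from one time on. Then $k\neq0$, contrary to Lemma~\ref{l:convex}.
\end{proof}

We take the limit line as the $x$-axis. By \eqref{e:circle},
\begin{equation}\label{e:cone}
|y|=o\big(|x|+\sqrt{|t|}\big)\quad\text{on the cluster, as }(\gamma,t)\to(0,0).
\end{equation}

\subsection{The tips}
The proof of the next result adapts the comparison with translating solutions in \cite{An91b,CS}.

\begin{prop}\label{p:cap}
At late times each hairpin has exactly one vertical tangent, at its \emph{tip}. Let $\xi$ be the $x$-coordinate of the tip and $r$ its radius of curvature. Fix $\delta\in(0,1)$.
\begin{itemize}
\item[(a)] Near the origin and at late times, the set $\{|\sin\theta|\geq\delta\}$ consists of one arc around each tip, called its \emph{cap}. On the cap, $r|k|=|\sin\theta|+o(1)$.
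\item[(b)] We have $r=o(\sqrt{|t|})$, $|\xi|/\sqrt{|t|}\to\infty$ and $\frac d{dt}|\xi|=-1/r$.
\item[(c)] As a function of $|\xi|$, the radius satisfies $|r(x)-r(x')|\leq o(1)\big(r(x)+|x-x'|\big)$ as $x,x'\to0$.
\end{itemize}
\end{prop}
\begin{proof}
\textbf{Step 1: counting tangents.} Let $e$ be non-vertical. Consider a path of critical points of $e\cdot\gamma$ that comes arbitrarily close to the origin. Its value is monotone, so it tends to $0$, and the path converges to the origin by \eqref{e:cone}. Such maxima are positive and such minima are negative. So there is exactly one between consecutive zeros in Lemma~\ref{l:zeros}. There is none beyond the last zero on an end, because by \eqref{e:cone} a positive maximum there would be followed by a positive minimum. Thus each non-horizontal direction is attained once on each hairpin, and is not attained on the ends near the origin.

Fix $\delta'>0$. Decrease $R$ so that $|\sin\theta|<\delta'/2$ on the ends and $k$ is bounded at the endpoints of the cluster. By compactness and Sturm's theorem, there is a time $t_0$ at which $\sin(\theta-\alpha)$ has exactly one zero per hairpin, a simple one, for all $\alpha$ with $|\sin\alpha|\geq\delta'$.

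\textbf{Step 2: the profile.} For these $\alpha$ and small $|\lambda|$, the Jacobi field
\[
J=\sin(\theta-\alpha)-\lambda k
\]
has the same number of zeros at $t_0$, and never vanishes at the endpoints. Fix $\Lambda$, let $t$ be late, and let $|\lambda|\leq\Lambda\sqrt{|t|}$. At the minima of $f$ at time $t/2$ we have $\lambda k=o(1)$, so $J$ alternates in sign there. Hence no zero has been lost, and $J$ has no double zero at time $t$.

At a point with $|k|\geq1/(\Lambda\sqrt{|t|})$, choose $\alpha$ with $\cot(\theta-\alpha)=k_\theta/k$, and put $\lambda=\sin(\theta-\alpha)/k$. Then $J$ has a double zero, so $|\sin\alpha|<\delta'$. Since $\delta'$ is arbitrary, $k_\theta/k=\cot\theta+o(1)$ at such points of a cap. Integrating from the tip proves (a) along any sequence of times with $r=O(\sqrt{|t|})$.

\textbf{Step 3: the size of the cap.} Orient the cap so that $k>0$ and $\theta\in(0,\pi)$. Fix $0\leq\chi\in C_c^\infty(0,\pi)$ with $\int\chi/\sin\theta\,d\theta=1$, and put $\tilde r=\int\chi/k\,d\theta$. At fixed $\theta$ we have $(1/k)_t=-k_{\theta\theta}-k$. So whenever $r=O(\sqrt{|t|})$,
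\begin{equation}\label{e:rtilde}
\tilde r\sim r,\qquad\tilde r_t=-\int k(\chi''+\chi)\,d\theta=o(1/r).
\end{equation}
Thus $(\tilde r^2)_t=o(1)$, and at late times $r/\sqrt{|t|}$ cannot fall from a fixed value $\eta$ to $\eta/2$. If $r\neq o(\sqrt{|t|})$, then $r\gtrsim\sqrt{|t|}$ at all late times. But $x_t=x_{ss}$ gives $\frac d{dt}|\xi|=-1/r$, so $|\xi|\lesssim\sqrt{|t|}$. This contradicts Lemma~\ref{l:blowup}(ii). We have proved (a) and (b), and (c) follows from \eqref{e:rtilde}.
\end{proof}

In particular, (i) fails exactly when the singularity is of Type~II. At distance at least $\Lambda r$ from each adjacent tip, the interior estimates for graphs of bounded slope apply. They show that $\km$ is asymptotic to the largest value of $1/r$.

From now on we divide the cluster at the tips, so that the sheets are graphs $y^1,\dots,y^m$. Tip $j$ joins sheets $j$ and $j+1$. Let $\vs_j=\pm1$ be the sign of $k$ there, and put $D_j=y^{j+1}-y^j$. Then
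\begin{equation}\label{e:D}
\partial_tD_j=(\kappa\,\partial_xD_j)_x,\qquad
\kappa=\int_0^1\frac{d\lambda}{1+(\lambda y^{j+1}_x+(1-\lambda)y^j_x)^2}.
\end{equation}
The zeros of $D_j$ away from the tips are crossings. So they are simple, and there are at most $N$ of them.

When we discuss a single tip, we drop the index and assume $\xi>0$, rotating by $\pi$ if necessary. By Proposition~\ref{p:cap}(a),
\begin{equation}\label{e:reaper}
\vs D(\xi-w,t)=2r\arccos(e^{-w/r})+o(r+w)\qquad\text{for }0\leq w\leq\xi .
\end{equation}

\section{A Harnack inequality for solutions with few zeros}\label{s:harnack}
\begin{lem}\label{l:harnack}
For each $N\geq0$ there are $C,\delta>0$ with the following property. Let $u_t=(\kappa u_x)_x$ on $[-4,4]\times[-4,0]$, with $\|\kappa-1\|_{C^2}\leq\delta$. If each $u(\cdot,t)$ changes sign at most $N$ times, then
\[
\sup_{[-2,2]\times[-2,-1]}|u|\leq C\sup_{[-1,1]}|u(\cdot,0)|.
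\]
\end{lem}
\begin{proof}
Let $g_1=(t+3)_+$, $g_2=(1-4t-x^2)_+$ and $g=g_1^{M^2}g_2^M$. It suffices to find $M$ such that $\max|u|g\leq M\max_{t=0}|u|g$ when $\delta=1/M$. Suppose that this fails for every $M$. Let $(x_0,t_0)$ be a maximum point of $|u|g$, and let $\psi=-\log g$. At this point set
\[
\omega^2=\psi_x^2+\frac{M^2}{g_1},\qquad\text{where}\quad
\psi_x=\frac{2Mx_0}{g_2},\quad\psi_t=-\frac{M^2}{g_1}+\frac{4M}{g_2}.
\]
Treating $|x_0|\leq\frac12$ and $|x_0|\geq\frac12$ separately, we find $g_2\omega\gtrsim M$. Also $g_1\omega^2\geq M^2$ and $\omega\gtrsim M$. So along a subsequence with $\psi_x/\omega\to\lambda$,
\[
\psi(x_0+X/\omega,\,t_0+S/\omega^2)-\psi(x_0,t_0)\longrightarrow\lambda X+(\lambda^2-1)S
\]
locally uniformly. In these variables, $u/u(x_0,t_0)$ subconverges to a solution $v$ of the heat equation for $S\leq S_*$, where $S_*=\lim\omega^2|t_0|\in[0,\infty]$. Write $v=e^{\lambda X+\lambda^2S}w(X+2\lambda S,S)$. Then $w$ solves the heat equation, $|w|\leq e^{-S}$, and $w(0,0)=1$.

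If $S_*<\infty$, our assumption gives $w(\cdot,S_*)=0$. This contradicts backward uniqueness for bounded solutions. If $S_*=\infty$, the bound $|w|\leq e^{-S}$ for all $S\in\R$ forces the Fourier transform of $w(\cdot,0)$ to be supported in $\{\pm1\}$. Since $w(\cdot,0)$ is bounded, it equals $\cos X$. Then $u(\cdot,t_0)$ has more than $N$ sign changes for large $M$, a contradiction.
\end{proof}

Applying the lemma along a chain of small rectangles gives, when the domain is large enough,
\begin{equation}\label{e:chain}
|u(x,t-h)|\leq C^{2+x^2/h}\sup_{[-1,1]}|u(\cdot,t)|\qquad(0<h\leq1).
\end{equation}

We say that $u$ is \emph{$(\delta,N)$-regular at scale $\ell$} about $(x_0,t_0)$ if $u(x_0+\ell x,t_0+\ell^2t)$ solves such an equation on $[-\delta^{-1},\delta^{-1}]\times[-\delta^{-1},-\delta]$, with $\|\kappa-1\|_{C^2}\leq\delta$ and at most $N$ sign changes. We put
\[
H(\ell)=\sup_{|x-x_0|\leq\ell}|u(x,t_0-\ell^2)|.
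\]

\begin{prop}\label{p:growth}
Given $N$ and $\ep>0$, there are $C,\delta>0$ such that the following holds. If $\ell_2\geq2\ell_1$ and $u$ is $(\delta,N)$-regular at all scales in $[\ell_1,\ell_2]$, then
\[
H(\ell_2)\leq C(\ell_2/\ell_1)^{N+\ep}H(\ell_1).
\]
\end{prop}
\begin{proof}
By iteration and \eqref{e:chain}, it suffices to find $L\geq2$ and $\delta$ for which regularity at scale $1$ implies $H(L)\leq L^{N+\ep}H(1)$. Normalize $H(1)=1$ and let $\delta\to0$. By \eqref{e:chain} we obtain limits $v$ that solve the heat equation on $\R\times(-\infty,-1)$ and have at most $N$ sign changes. Their local bounds depend only on $N$. It is enough to prove $H(L)\leq C(N)L^N$ for such $v$ and dyadic $L\geq2$.

Let $G(y,h)$ be the heat kernel. By \eqref{e:chain} and Tychonoff's uniqueness theorem, there is $h_0>0$ with $v(\cdot,s)=G(\cdot,h)*v(\cdot,s-h)$ for $s\leq-3$ and $h\leq h_0$. We claim that, for $h_0$ small,
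\begin{equation}\label{e:integrable}
\int|v(y,s)|\,G(y,h_0-3-s)\,dy<\infty\qquad(s\leq-3).
\end{equation}
For $s=-3$ this follows from \eqref{e:chain}. Suppose it holds for $s$. Write $v(\cdot,s-h)=f_-+f_0+f_+$, where $f_0$ has compact support and $f_\pm$ has one sign and is supported in $\pm[0,\infty)$. The function $G(\cdot,h)*f_\pm$ is bounded on the opposite half-line. Hence $G(\cdot,h)*|f_\pm|\leq|v(\cdot,s)|+C$ on $\R$. Tonelli's theorem gives \eqref{e:integrable} for $s-h$, and the claim follows.

By Fubini's theorem, $v(\cdot,-3)=G(\cdot,L^2-3)*v(\cdot,-L^2)$. Differentiate this at most $N$ times at $x=0$. For every polynomial $P$ of degree at most $N$ whose largest coefficient has modulus one, we get
\[
\Big|\int P(y/L)\,v(y,-L^2)\,G(y,L^2-3)\,dy\Big|\leq CL^N .
\]
Choose $P$ so that the integrand is nonnegative. For $L\geq4$, Lemma~\ref{l:harnack} and interior estimates give $|v_y(y,-L^2)|\leq CH(L/2)/L$ on $[-L,L]$. If $H(L)\geq\frac12H(L/2)$, it follows that $|v(\cdot,-L^2)|\geq\frac12H(L)$ on a subinterval of length $cL$, and so $H(L)\leq CL^N$. In all cases $H(L)\leq\frac12H(L/2)+CL^N$, and induction completes the proof.
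\end{proof}

About $(0,0)$, the function $D$ is $(\delta,N)$-regular at all small scales. Hence
\begin{equation}\label{e:lower}
H(\ell)=\sup_{|x|\leq\ell}|D(x,-\ell^2)|\geq c_\ep\ell^{N+\ep}.
\end{equation}

\section{Polynomial bounds}\label{s:bound}
\subsection{The difference is frozen ahead of a tip}
Define
\[
W(\ell)=\sup\{|D(x,t)|:\ \ell/2\leq x\leq2\ell,\ t\geq-\ell^2,\ x\leq\xi(t)\}.
\]
By \eqref{e:cone}, $W(\ell)=o(\ell)$. By \eqref{e:reaper}, $r\leq W(\ell)$ on $[\ell,2\ell]$.

\begin{lem}\label{l:freeze}
Let $\delta>0$, let $\eta>0$ be small depending on $\delta$, and let $\ell$ be small depending on both. Put $D_*=\vs D(\ell,-\eta\ell^2)$. Then
\[
|\pi r(\ell)-D_*|\leq\delta W(\ell),\qquad|D(\ell,t)|\leq|D_*|+\delta W(\ell)\quad(t\geq-\eta\ell^2).
\]
If $D_*\geq2\delta W(\ell)$, then $D(\ell,t)\neq0$ from time $-\eta\ell^2$ until the tip reaches $\ell$.
\end{lem}
\begin{proof}
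Write $W=W(\ell)$, fix a large $\Lambda$, and let $\xi(t_1)=\ell+\Lambda W$. For $-\eta\ell^2\leq t\leq t_1$, put $w=\frac12\min\{\ell,\xi(t)-\ell\}$. By Proposition~\ref{p:cap}, both sheets have slope at most one on the backward parabolic cylinder of radius $w$ at $(\ell,t)$. Interior estimates for \eqref{e:D} give $|D_t(\ell,t)|\leq CW/w^2$. Since $dt=r\,|d\xi|$,
\[
|\vs D(\ell,t)-D_*|\leq C\eta W+\int_{\ell+\Lambda W}^{2\ell}\frac{CW^2\,d\xi}{(\xi-\ell)^2}\leq C\Big(\eta+\frac1\Lambda\Big)W .
\]
For $t\geq t_1$, Proposition~\ref{p:cap}(c) gives $r(\xi(t))=r(\ell)+o(W)$. So by \eqref{e:reaper}, $|D(\ell,t)|\leq\pi r(\ell)+o(W)$, and
\[
\vs D(\ell,t_1)=\pi r(\ell)+O(e^{-\Lambda}W)+o(W).
\]
This proves both inequalities. If $D_*\geq2\delta W$, then $\pi r(\ell)\geq\delta W$. For $t\geq t_1$ the two points over $x=\ell$ then lie in a cap, where $D\neq0$.
\end{proof}

\begin{lem}\label{l:W}
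Let $g>0$ on $(0,\ell_0]$ satisfy $g(x')\leq Kg(x)$ for $x/2\leq x'\leq2x$. Suppose that for each $\eta>0$,
\[
|D(x,t)|\leq C_\eta\,g(x)\qquad\text{for small $x$ and }-4x^2\leq t\leq-\eta x^2.
\]
Then $W\leq Cg$. The constant depends on $g$ only through $K$, the constants $C_\eta$, and a lower bound for $g(\ell_0)$.
\end{lem}
\begin{proof}
For small $\ell$, Lemma~\ref{l:freeze} gives $W(\ell)\leq Cg(\ell)+\frac1{2K}\sup_{\ell/2\leq x\leq2\ell}W(x)$. Iterate this inequality and use that $W$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{t:bound}}
\begin{proof}[The integral bound]
Since $\int_t^0dt'/r=\xi(t)$ and $|t|=\int_0^\xi r\,dx$, it suffices to show
\begin{equation}\label{e:area}
\int_0^\ell r\,dx\gtrsim\ell^{N+1+\ep}
\end{equation}
for small dyadic $\ell$. Choose a dyadic $\ell'\leq\ell$ that maximizes $\ell'H(\ell')$. By this choice and Proposition~\ref{p:growth}, we have $H\lesssim g$ at all small dyadic scales, where
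\[
g(x)=H(\ell')\max\{\ell'/x,\ (x/\ell')^{N+1}\}.
\]
By \eqref{e:chain}, \eqref{e:lower} and Lemma~\ref{l:W}, $W\leq Cg$ with $C$ independent of $\ell$.

As $\ell\to0$, the functions $\vs D(\ell'x,\ell'^2t)/H(\ell')$ therefore subconverge to a nonzero solution $v$ of the heat equation for $t<0$. It has at most $N$ sign changes, and it extends smoothly to $t=0$ for $x>0$. By Lemma~\ref{l:freeze},
\[
\pi r(\ell'x)/H(\ell')\to v(x,0).
\]
By Lemma~\ref{l:harnack}, $v(\cdot,0)$ does not vanish identically on $(\frac12,1)$. Hence
\[
\int_0^{\ell}r\,dx\gtrsim\ell'H(\ell')\geq\ell H(\ell),
\]
and \eqref{e:lower} gives \eqref{e:area}.
\end{proof}

\begin{proof}[The pointwise bound]
Fix a late time $t_0$. Let $\xi_0$ and $r_0$ be the position and radius of the tip at that time, and let $L=\sqrt{|t_0|}$.

We claim that $D$ has no zero, apart from the tip, with $|x-\xi_0|\leq L/4$ and $t_0-L^2/4\leq t\leq t_0$. Let $\zeta(t)$ be the largest zero of $D$ in $[0,\xi(t))$, or $0$ if there is none. This function is continuous. The area $A(t)=\int_\zeta^\xi\vs D\,dx$ is nonnegative. It decreases at the rate given by the turning angle of the arc $x\geq\zeta$, which is at least $\pi-o(1)$. So $A(t)\geq3|t|$.

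If the claim fails, then $\xi_0-L/4\leq\zeta(t)\leq\xi_0$ at some time $t$ in the given interval. Keep the vertical line $x=\zeta(t)$ fixed. Between $t$ and $t_0$, the signed area to its right decreases by at most $2\pi L^2/4$. At time $t_0$ this area is $o(L^2)$ by \eqref{e:reaper}. This contradicts $A(t)\geq3L^2$ and proves the claim.

Now let $H$ be centered at $(\xi_0,t_0)$. By Proposition~\ref{p:cap}(c), the tip travels from $\xi_0+w$ to $\xi_0$ in time at most $2r_0w+o(w^2)$. The other tips of the two sheets lie in $x<0$ and satisfy Proposition~\ref{p:cap}(b). So for each $\delta$ there are $\Lambda$ and $\ell_0$, independent of $t_0$, such that $D$ is $(\delta,N)$-regular at all scales in $[\Lambda r_0,\ell_0]$. By the claim, it is $(\delta,0)$-regular at all scales in $[\Lambda r_0,\delta L/4]$.

We have $H(\ell_0)\gtrsim1$, and $H(\Lambda r_0)\lesssim r_0$ by \eqref{e:reaper}. Two applications of Proposition~\ref{p:growth} give
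\[
1\lesssim L^{-N-\ep}H(\delta L/4)\lesssim L^{-N-\ep}(L/r_0)^\ep r_0 .
\]
Thus $r_0^{1-\ep}\gtrsim|t_0|^{N/2}$. Since $\ep$ is arbitrary, the bound follows.
\end{proof}

\section{Exact rates}\label{s:rates}
We write the rescaled sheets as $Y^i(X,\tau)=e^\tau y^i(e^{-\tau}X,t)$.

\subsection{A primitive of the velocity}
Dilations generate the Jacobi field $\gamma\cdot\bN-2tk$. Let $B$ be a caloric primitive of it on the cluster. Neves \cite{Ne} used this function for Lagrangian flows. It is single-valued also on a closed cluster, because its period is constant in time and tends to zero.

On each sheet, $B$ has bounded time derivative at $x=0$. Moreover $\int|B_s|\,ds\to0$ on each hairpin. So we can normalize $B$ to be $O(|t|)$ at $x=0$ on every sheet. Then
\[
\beta=e^{2\tau}B\quad\text{is bounded on compact sets, and}\quad\beta_\sigma=\phi .
\]

\begin{lem}\label{l:dichotomy}
One of the following holds.
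\begin{itemize}
\item[(P$'$)] $|\beta|\lesssim e^{-\tau/2}(1+|\Gamma|)^{5/2}$.
\item[(L$'$)] There are functions $b_i(\tau)$, with $b=\max|b_i|>0$, such that $|\beta|\lesssim b(1+|\Gamma|)^{5/2}$ and
\[
\beta=\tfrac12b_i(X^2-1)+o(b)\quad\text{in }C^\infty_{loc}\text{ on sheet }i.
\]
Moreover $b(\tau+s)/b(\tau)\to1$ locally uniformly in $s$.
\end{itemize}
\end{lem}
\begin{proof}
Let $M(\ell)$ be the supremum of $|B|$ over $|\gamma|\leq\ell$, $t\geq-\ell^2$, and let $Q(\ell)=\sup_{\ell'\geq\ell}M(\ell')\ell'^{-5/2}$. If $Q$ is bounded, then (P$'$) holds. Assume that $Q(\ell)\to\infty$ as $\ell\to0$.

Rescale parabolically by $\ell^{-1}$ and divide $B$ by $Q(\ell)\ell^{5/2}$. The result is bounded by $L^{5/2}$ on the region of size $L\geq1$. By Liouville's theorem, it subconverges on each sheet to a combination of $1$, $x$ and $x^2+2t$.

The suprema over these regions converge too, although tips enter near $t=0$. Indeed, compare with $|\gamma-z|^2+2(t+\eta)$ in the disc of radius $\eta^{1/4}$ about a point $z$. This bounds the values at $z$ for $t\geq-\eta$ by the values in the disc at time $-\eta$, up to an error $C\sqrt\eta$.

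Call $\ell$ a \emph{record} if $M(\ell)\geq\frac12Q(\ell)\ell^{5/2}$. There are arbitrarily small records. Since the limits have degree at most two, a small record satisfies $M(\ell/L)\geq cL^{-2}M(\ell)$, with $c$ independent of $L$. For a fixed large $L$, this produces another record in $[\ell/L,\ell/2]$. Hence $M(\ell)\asymp Q(\ell)\ell^{5/2}$ for all small $\ell$, and every limit is nonzero.

Write the $2$-jet of $\beta$ at $X=0$ on sheet $i$ as $\beta_i^0+\beta_i^1X+\frac12b_i(X^2-1)$, and put $\nu=\max_i\{|\beta_i^0|,|\beta_i^1|\}$. We have shown that $\nu+b\asymp e^{2\tau}M(e^{-\tau})$. The form of the limits gives, for $0\leq s\leq1$,
\[
b_i(\tau+s)=b_i(\tau)+o(\nu+b),\qquad\nu(\tau+s)\geq e^s\nu(\tau)-o(\nu+b).
\]
If $\nu\geq\ep b$ at a sufficiently large time, then this inequality persists at integer steps and $\nu$ grows exponentially. But $\nu$ is bounded. Thus $\nu=o(b)$, which gives (L$'$).
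\end{proof}

\subsection{Power rates}
\begin{proof}[Proof that \textup{(P$'$)} implies \textup{(P)}]
We have $Y^i_\tau=\pm\phi\sqrt{1+(Y^i_X)^2}$ and $Y^i\to0$. Interior estimates for $B$, followed by integration in $\tau$, give
\begin{equation}\label{e:Ydecay}
|Y^i|+|Y^i_X|\lesssim e^{-\tau/2}(1+|X|)^{5/2}
\end{equation}
on compact sets. By Lemma~\ref{l:W}, $r(x)\lesssim x^{3/2}$ for every tip. So $|t|\lesssim|\xi|^{5/2}$, which means $e^\tau|\xi|\gtrsim e^{\tau/5}$. The same argument now gives \eqref{e:Ydecay} for all $|X|\leq2e^{\tau/20}$. In this region $\kappa-1=O(e^{-\tau/2})$.

Fix a tip. Let $w$ be $D(e^{-\tau}X,t)$, cut off between $|X|=e^{\tau/20}$ and $|X|=2e^{\tau/20}$. Let $\mathcal H^1$ be the Sobolev space with weight $e^{-X^2/2}$, and let $\mathcal H^{-1}$ be its dual. Multiplication by $X$ is bounded from $\mathcal H^1$ to the weighted $L^2$ space. So \eqref{e:D} gives, for every $K$,
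\[
\|w_\tau-w_{XX}+Xw_X\|_{\mathcal H^{-1}}\leq Ce^{-\tau/2}\|w\|_{\mathcal H^1}+C_Ke^{-K\tau}.
\]

We measure decay in $L^2([\tau,\tau+1];\mathcal H^1)$ and expand in the monic Hermite polynomials $He_j$. If $w=O(e^{-\alpha\tau})$, then variation of constants gives
\[
w=\sum_{\alpha\leq j<\alpha'}\lambda_je^{-j\tau}He_j+O(e^{-\alpha'\tau})
\]
for each non-integer $\alpha'\in(\alpha,\alpha+\frac12]$. Start from $\alpha=3/2$ and repeat. By \eqref{e:lower}, we reach a first nonzero coefficient $\lambda_n$, with $n\geq2$. Hence
\begin{equation}\label{e:hermite}
e^{n\tau}D(e^{-\tau}X,t)\to\lambda_nHe_n(X)\quad\text{in }C^1_{loc}.
\end{equation}
Since $He_n$ has $n$ simple zeros, $n\leq N$.

Lemma~\ref{l:W} gives $W(x)\lesssim x^n$. Letting $\delta,\eta\to0$ in Lemma~\ref{l:freeze}, we obtain $\vs\lambda_n>0$ and $\pi r(x)\sim|\lambda_n|x^n$. Therefore $|t|=\int_0^\xi r\,dx\sim\xi r(\xi)/(n+1)$, and (P) follows.
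\end{proof}

\subsection{The $\log\log$ rate}
Assume (L$'$). Let $\rho_j$ be the maximum of $|\Gamma|$ on hairpin $j$. It is attained in the cap, and $\rho_j\sim e^\tau|\xi_j|$. Define
\[
a_i=Y^i_X(0,\tau),\qquad d_j=a_{j+1}-a_j,\qquad c_j=\vs_j\rho_je^{-\rho_j^2/2},
\]
and let $d=\max|d_j|$, $c=\max|c_j|$ and $\rho=\min\rho_j$. For a closed cluster the indices are cyclic. Otherwise we put $c_0=c_m=0$.

\begin{lem}\label{l:flux}
We have $b+\max|Y^i(0,\tau)|\lesssim c$, and
\begin{equation}\label{e:ode}
\sqrt{2\pi}\,a_i'=c_i-c_{i-1}+o(c).
\end{equation}
\end{lem}
\begin{proof}
The function $E=pe^{-|\Gamma|^2/2}$ equals $c_j$ at the maximum on hairpin $j$, and $q=0$ there. Integrate \eqref{e:pq} along sheet $i$, from one maximum to the next. On $|X|\leq\Lambda$ we have $\phi q=b_iX^2+o(b)$. On the rest we integrate by parts:
\[
\int\beta_\sigma q\,d\mu=\big[\beta qe^{-|\Gamma|^2/2}\big]-\int\beta(1-\hat kp-q^2)\,d\mu .
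\]
By (L$'$) and the bound on total curvature, this part is $O(be^{-\Lambda^2/4})$. Terms at an endpoint of the cluster are doubly exponentially small, whereas $b\gtrsim e^{-\tau}$. Letting $\Lambda\to\infty$, we find
\[
c_i-c_{i-1}=\sqrt{2\pi}\,b_i+o(b).
\]
So $b\lesssim c$. Integrating only from $X=0$ to a maximum gives $|E|\lesssim c+b$ at $X=0$, which bounds $Y^i(0,\tau)$. Finally, $Y^i_\tau=b_iX+o(b)$ in $C^1_{loc}$, so $a_i'=b_i+o(b)$.
\end{proof}

\begin{lem}\label{l:distance}
We have $c=O(d^{10})$ and $Y^{j+1}-Y^j=d_jX+o(d)$ in $C^1_{loc}$. For each $j$,
\begin{equation}\label{e:rho}
\pi/\rho_j^2=\vs_jd_j+o(d),
\end{equation}
\begin{equation}\label{e:rlog}
\pi r_j(x)=x\big(\vs_jd_j(\tau)+o(d(\tau))\big)\qquad\text{for }e^{-\tau}\leq x\leq e^{-\tau}/d(\tau).
\end{equation}
\end{lem}
\begin{proof}
Let $h_0=b+\max|Y^i(0,\tau)|$ and $h=d+h_0$. Then $h\to0$. Since $p_\sigma=(p+\phi)q$, we have $|\hat k|\lesssim h_0$ on compact sets. Hence $Y^{j+1}-Y^j=d_jX+O(h_0)$ in $C^1_{loc}$.

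The derivatives of $d_j$ and $Y^i(0,\tau)$ are $O(b)$. So the slow variation of $b$ gives $h(\tau+s)\leq C_\ep e^{\ep|s|}h(\tau)$. By Lemma~\ref{l:W},
\begin{equation}\label{e:Wlog}
r_j(x)\leq W(x)\lesssim x\,h(-\log x).
\end{equation}
Substituting this into $\frac12e^{-2\tau}=\int_0^{|\xi_j|}r_j\,dx$ gives $1\lesssim\rho_j^3h$. Thus $c=O(h^{10})$. By Lemma~\ref{l:flux}, it follows that $h\sim d$ and $|d_j'|=O(d^{10})$. In particular, $d_j$ changes by $o(d)$ on time intervals of length $1/d$. Now \eqref{e:rlog} follows from Lemma~\ref{l:freeze}.

By \eqref{e:rlog} and \eqref{e:Wlog}, for $1\leq P\leq1/d$,
\[
2\pi e^{2\tau}\int_0^{Pe^{-\tau}}r_j\,dx=P^2\big(\vs_jd_j+o(d)\big)+O(d).
\]
The left side equals $\pi$ when $P=e^\tau|\xi_j|$. This proves \eqref{e:rho} if $e^\tau|\xi_j|\leq1/d$. Otherwise take $P=1/d$. Then $d_j=o(d)$ and $\rho_j^{-2}=o(d)$, so \eqref{e:rho} holds again.
\end{proof}

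\begin{proof}[Proof that \textup{(L$'$)} implies \textup{(L)}]
By \eqref{e:rho},
\begin{equation}\label{e:cd}
\frac\pi{\rho^2}\sim d,\qquad\log\frac1c\sim\frac\pi{2d},\qquad\sum_jc_jd_j\asymp cd .
\end{equation}
Let $\hat a$ be the vector $a=(a_i)$ minus its mean, so that $|\hat a|\asymp d$. Summation by parts in \eqref{e:ode} gives $\sqrt{2\pi}\,\hat a\cdot\hat a'=-\sum c_jd_j+o(cd)$. Hence $-|\hat a|'\asymp c$, and
\begin{equation}\label{e:intc}
\int_\tau^\infty c\asymp d(\tau).
\end{equation}

We claim that $d\sim\pi/(2\log\tau)$. Fix a small $\eta>0$, let $\tau_2$ be large, and put $L=\pi/(2\log\tau_2)$.

Suppose $d(\tau_2)\leq(1-2\eta)L$. Let $\tau_1$ be the last earlier time with $d=(1-\eta)L$. By \eqref{e:cd}, $c\leq\tau_2^{-1-\eta/2}$ on $[\tau_1,\tau_2]$. Then \eqref{e:ode} gives $\eta L\lesssim\tau_2^{-\eta/2}$, which is false.

Suppose $d(\tau_2)\geq(1+2\eta)L$. While $d\geq(1+\eta)L$ we have $c\geq\tau_2^{-1+\eta/2}$. Since $c$ is integrable, there is $\tau_1\in(\tau_2/2,\tau_2)$ with $d(\tau_1)=(1+\eta)L$ and $d\geq d(\tau_1)$ on $[\tau_1,\tau_2]$. On this interval \eqref{e:intc} gives $d\lesssim L$ and $|a-a(\tau_1)|\lesssim L$. For each $j$, either $|c_j|\leq cd$, or $\rho_j\sim\rho$ and so $\vs_jd_j\sim d$. In both cases $c_j(d_j-d_j(\tau_1))\geq-o(cL)$. Therefore
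\[
\frac{\sqrt{2\pi}}2\frac d{d\tau}|a-a(\tau_1)|^2=-\sum_jc_j\big(d_j-d_j(\tau_1)\big)+o(cL)\leq o(cL).
\]
By \eqref{e:intc}, $|a(\tau_2)-a(\tau_1)|=o(L)$. This contradicts $d(\tau_2)-d(\tau_1)\geq\eta L$, and the claim is proved.

Thus $\rho^2\sim2\log\tau$. The closest tip has $|\xi|\sim\rho e^{-\tau}$, and by \eqref{e:rlog} its curvature is asymptotic to $\rho^2/|\xi|\sim\rho e^\tau$. Since $e^{-2\tau}=2|t|$ and $\log\tau\sim\log|\log|t||$, this is (L).
\end{proof}

This completes the proof of Theorem~\ref{t:rates}.

\begin{proof}[Proof of Corollary \ref{c:two}]
When $m=2$, the crossings of the cluster are the zeros of the single function $D$. By Lemma~\ref{l:freeze} and the bounds on $W$ above, there are none near the origin with $|x|\geq\Lambda\sqrt{|t|}$, if $\Lambda$ is large. This holds also on a side without a tip, where only the interior estimate in the proof of that lemma is needed.

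In the region $|x|\leq\Lambda\sqrt{|t|}$ there are exactly $n$ zeros in case (P), by \eqref{e:hermite}. There is exactly one in case (L), by Lemma~\ref{l:distance}. In the latter case every tip has $|d_j|=d$, so it has the rate of the closest tip.
\end{proof}

\section{Generic singularities}\label{s:generic}
\subsection{Loops}
Each crossing divides the curve into two \emph{loops}. For a loop, let $A=\frac12\oint(x\,dy-y\,dx)$ and $\Theta=\int k\,ds$. A variation with normal velocity $V$ changes $A$ at the rate $-\int V\,ds$. In particular $A_t=-\Theta$. As long as the crossing is transverse, $\Theta\notin\pi\mathbb Z$. We say that a loop \emph{collapses} if its length tends to zero along a sequence $t\to T$. Then $A\to0$, because $A$ is monotone.

\begin{lem}\label{l:loop}
For each tip $j$ of a singular cluster there is a collapsing loop with $\vs_j\Theta>\pi$.
\end{lem}
\begin{proof}
For a large $\Lambda$, the function $D_j$ has a zero with $|x|\leq\Lambda\sqrt{T-t}$ at arbitrarily late times. Otherwise Proposition~\ref{p:growth} with $N=0$ would give $H(\ell)\gtrsim\ell^{1/2}$, contrary to \eqref{e:cone}. At such a time, the zero closest to the tip closes a short loop with $\vs_j\Theta>\pi$. There are only finitely many loops, so one of them occurs at arbitrarily late times.
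\end{proof}

In the Type~I case the curve is eventually locally convex, so all loops collapse and have $|\Theta|>\pi$.

Curves with only transverse crossings form an open dense set of immersions. On this set, $N$ is upper semicontinuous, so it is locally constant on an open dense subset. Near each point of that subset there is $t_0$ such that the loops can be labeled continuously for $t_0\leq t<T$. The set of loops for which $A\Theta$ takes a negative value on $[t_0,T)$ is lower semicontinuous. So this set, too, is locally constant on an open dense subset.

We cover the resulting open dense set by countably many connected open sets $\mathcal U$ on which all these data are constant. If $N=0$ on $\mathcal U$, then alternative (a) of Theorem~\ref{t:generic} holds by \cite{GH,Gr87}. We assume $N\geq1$.

\begin{lem}\label{l:T}
The singular time $T$ is continuous on $\mathcal U$.
\end{lem}
\begin{proof}
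It is lower semicontinuous by continuous dependence. A given flow has a collapsing loop with $|\Theta|>\pi$, and $A\Theta>0$ for this loop. So the same loop has $A\Theta\geq0$ throughout $\mathcal U$. This gives $T\leq t+|A(t)|/\pi$ on $\mathcal U$, and upper semicontinuity follows.
\end{proof}

\subsection{Two loops cannot collapse together stably}
A smooth field $Z:S^1\to\R^2$ generates the Jacobi field $V$ with initial value $Z\cdot\bN$. At any $t_1<T$, the functions $V(\cdot,t_1)$ obtained in this way are dense in $C^1$. Indeed, backward uniqueness for the adjoint equation \cite{LM} gives density in $L^2$ at slightly earlier times, and parabolic smoothing does the rest. We fix a countable dense set $\mathcal Z$ of smooth fields.

For two loops $\lambda_1,\lambda_2$ with $|\Theta_1|>\pi$, define
\[
\mathcal L(V)=\int_{\lambda_2}V\,ds-\frac{\Theta_2}{\Theta_1}\int_{\lambda_1}V\,ds .
\]
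Then $-\mathcal L(V)$ is the variation of $A_2$ at a fixed value of $A_1$.

\begin{lem}\label{l:nowhere}
Fix $\lambda_1,\lambda_2$, $Z\in\mathcal Z$ and $K\in\mathbb N$. Let $\mathcal S\subset\mathcal U$ be the set of initial curves such that $|A_1(t_0)|\geq1/K$, $A_1\to0$ as $t\to T$, and
\[
|A_2|\leq K|A_1|,\qquad|\mathcal L(V)|\geq\sqrt{|A_1|}/K\qquad\text{whenever }t\geq t_0,\ |A_1|<1/K .
\]
Then $\mathcal S$ is nowhere dense.
\end{lem}
\begin{proof}
The angle $\Theta_1$ stays in a fixed bounded interval. So the condition $A_1\to0$ means $|A_1|\leq C(T-t)$ with a fixed $C$. By Lemma~\ref{l:T}, $\mathcal S$ is closed in $\mathcal U$.

Suppose that it contains a segment $\gamma_0+uZ$, $0\leq u\leq u_0$. For small $\alpha>0$, let $F(u)$ be the value of $A_2$ at the time when $|A_1|=\alpha$. Then $F$ is smooth, $|F|\leq K\alpha$, and $|F'|\geq\sqrt\alpha/K$. Hence $u_0\leq2K^2\sqrt\alpha$, and so $u_0=0$.
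\end{proof}

\begin{prop}\label{p:unstable}
If a flow from $\mathcal U$ has a singular cluster that is not a simple cusp, then its initial curve lies in one of the sets $\mathcal S$.
\end{prop}
\begin{proof}
It suffices to find $Z\in\mathcal Z$ and two collapsing loops, with $|\Theta_1|>\pi$, such that $|\mathcal L(V)|\gtrsim\sqrt{T-t}$ at all late times.

In the first two cases we use a one-sided perturbation, an idea familiar from \cite{CCMS}. Choose $Z$ with $Z\cdot\bN>0$. By the maximum principle, $V$ has a positive lower bound up to time $T$.

\textbf{Case 1: the cluster is of kind (P).} Take the two zeros in \eqref{e:hermite} that are closest to the tip. They close collapsing loops $\lambda_1\subset\lambda_2$ with $0<\vs\Theta_2<\pi<\vs\Theta_1$. Thus
\[
\mathcal L(V)\geq\int_{\lambda_2\setminus\lambda_1}V\,ds\gtrsim\sqrt{T-t}.
\]

\textbf{Case 2: two tips have opposite signs.} Lemma~\ref{l:loop} gives collapsing loops with $\Theta_1>\pi$ and $\Theta_2<-\pi$. By the isoperimetric inequality,
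\[
\mathcal L(V)\geq\int_{\lambda_2}V\,ds\gtrsim\sqrt{|A_2|}\geq\sqrt{\pi(T-t)}.
\]

\textbf{Case 3: kind (L), with at least two tips, all of the same sign.} We may assume $\vs_j=1$ for all $j$. By \eqref{e:rho}, $d_j\geq-o(d)$. So $\sum d_j\neq0$, the cluster is not closed, and $m\geq3$.

We first show that $d_j\geq d/4$ for every $j$ and large $\tau$. When $d_j\leq d/2$, we have $c_j=o(c)$ by \eqref{e:rho}. Suppose this held for all large $\tau$. Then \eqref{e:ode} and \eqref{e:intc} would give $\sum_{i\leq j}a_i=o(d)$ and $\sum_{i>j}a_i=o(d)$. This is impossible, since the $a_i$ increase up to $o(d)$ and have a jump of size $d$. So $d_j>d/2$ at arbitrarily large times. On a later interval where $d_j\leq d/2$, starting with equality at $\tau_1$, equation \eqref{e:ode} gives $d_j'\geq-o(c)$. There $d_j\geq(\frac12-o(1))d(\tau_1)\geq d/4$, as asserted.

By Lemma~\ref{l:distance}, sheets $j$ and $j+1$ now cross at $X=o(1)$ at all late times. For $j=1,2$ these crossings close collapsing loops with $\pi<\Theta_j=\pi+o(1)$.

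Normalize $\theta$ so that it tends to $(i-1)\pi$ on sheet $i$. Let $G$ be smooth and convex, with $G=0$ on $(-\infty,\pi]$ and $G(2\pi)=1$. For a late time $t_1$, let $\Phi$ be caloric on the whole curve for $t\geq t_1$, with $0\leq\Phi\leq C$ and $\Phi=G(\theta)$ on the cluster at time $t_1$. Below, $o(1)$ refers to $t_1\to T$ and is uniform in $t$.

Let $f_1=C'(|\gamma|^2+2(t-t_1))$, with $C'$ so large that $f_1>\Phi+G(\theta)$ at the endpoints of the cluster. Since $G(\theta)$ is a subsolution, $\Phi\geq G(\theta)-f_1$ on the cluster. Huisken's formula applied to $(\Phi-f_1)_+$ gives, on the cluster,
\[
\int\Phi\,d\mu\leq\sqrt{2\pi}\sum_iG((i-1)\pi)+o(1)=\int G(\theta)\,d\mu+o(1).
\]
Hence $\int|\Phi-G(\theta)|\,d\mu=o(1)$. By interior estimates, $\Phi=G((i-1)\pi)+o(1)$ near $X=0$ on sheet $i$, once $T-t\leq\frac12(T-t_1)$. So $\mathcal L(\Phi_s)=1+o(1)$.

Finally, choose $Z\in\mathcal Z$ with $\int|V-\Phi_s|\,ds\leq\frac1{10}$ at time $t_1$. The $L^1$ norm of a Jacobi field does not increase. Therefore $\mathcal L(V)\geq\frac12$ at all late times.
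\end{proof}

\subsection{Proof of Theorem \ref{t:generic}}
By Lemma~\ref{l:nowhere}, Proposition~\ref{p:unstable} and Baire's theorem, it remains to treat Type~I singularities with $N\geq1$. Such a flow shrinks to a point. At some rational time $t_0$ it is locally convex, with turning number $\omega\geq2$ for a suitable orientation. We show that the set $\mathcal S'$ of initial curves with these properties is nowhere dense for each $t_0$.

Suppose that $\mathcal S'$ is dense near one of its points $\gamma_0$. On $\mathcal S'$ we have $T=t_0+A(t_0)/(2\pi\omega)$, where $A$ is the signed area of the whole curve. The function $k\cos(\theta/\omega)$ has integral zero and exactly two zeros, both simple. Choose $Z$ such that $V(\cdot,t_0)$ is $C^1$-close to it. For small $u$, choose $\tilde\gamma_0\in\mathcal S'$ within $o(u)$ of $\gamma_0+uZ$.

Let $h$ and $\tilde h$ be the support functions of the two flows, defined on $\R/2\pi\omega\mathbb Z$. Put
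\[
w(\theta,t)=\tilde h(\theta,t+\tilde T-T)-h(\theta,t).
\]
Then $w_t=k\tilde k(w_{\theta\theta}+w)$. Since $(\tilde T-T)/u$ is small, $-w(\cdot,t_0)/u$ is $C^1$-close to $k\cos(\theta/\omega)$. So $w(\cdot,t_0)$ has exactly two zeros, both simple. This remains true after a tiny translation of $\tilde\gamma$, so we may assume that the two flows shrink to different points.

As $t\to T$, the function $w$ then converges to a nonzero combination of $\cos\theta$ and $\sin\theta$. This limit changes sign $2\omega\geq4$ times, which contradicts Sturm's theorem. The rate in alternative (b) follows from Corollary~\ref{c:two}.\qed

\section{Existence of all rates}\label{s:exist}
We extend the one-parameter argument of \cite[\S5.3]{A+} to a simplex of initial curves.

\begin{proof}[Proof of Theorem \ref{t:exist}]
Write $n=2l+\iota$ with $\iota\in\{0,1\}$. Let $\Delta$ be the simplex $0=z_0\leq z_1\leq\dots\leq z_l\leq z_{l+1}=1$, and consider
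\[
\gamma^z_0(u)=\big(\cos u,\ P_z(\cos u)\sin u\big),\qquad P_z(x)=x^\iota\prod_{i=1}^l(x^2-z_i^2).
\]
If $z_l<1$, this curve is immersed. By symmetry and Sturm's theorem, its flow consists of two graphs $y=\pm v(x,t)$.

For $z$ in the interior of $\Delta$ there are $n$ transverse crossings. They divide the right half of the enclosed set into regions of areas $A_0,\dots,A_l$, which change at bounded rates. The outermost area $A_l$ decreases at a rate greater than $\pi$. Let $t_*(z)$ be the first time at which the flow becomes singular or ceases to have $n$ transverse crossings. Put $t_*=0$ on $\partial\Delta$.

At time $t_*$ some $A_i$ vanishes. Indeed, suppose that $t_*<T$ and all areas are positive. Then $v$ keeps $n$ sign changes beyond $t_*$, and its zeros remain simple by Sturm's theorem. This contradicts the definition of $t_*$. If $t_*=T$, some loop collapses, by Lemma~\ref{l:loop} or because the singularity is of Type~I. Every loop contains one of the two outermost ones, so $A_l\to0$.

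The function $t_*$ is continuous. Lower semicontinuity follows from continuous dependence. For upper semicontinuity at a point where $A_l$ vanishes at $t_*$, use $t_*\leq t+A_l(t)/\pi$. At any other point, including those of $\partial\Delta$, the flow is smooth beyond $t_*$. At suitable times just after $t_*$ it has fewer than $n$ crossings, all transverse, and this is an open condition.

Suppose that the areas never vanish all together at $t_*$. Then
\[
z\mapsto\frac{(A_0,\dots,A_l)}{A_0+\dots+A_l}\bigg|_{t=t_*(z)}
\]
maps $\Delta$ continuously into the boundary of the standard simplex. It sends each face $\{z_i=z_{i+1}\}$ into the face $\{A_i=0\}$. This contradicts the no-retraction theorem.

So for some interior $z$ all areas vanish at $t_*$, and then $t_*=T$. The limit curve lies in the $x$-axis. It cannot trace a segment twice \cite[Theorem~1.4]{ASS}, so it is a point.

This flow has only two vertical tangents and is not embedded, so it is not locally convex. By Lemma~\ref{l:blowup}, it forms a closed singular cluster. For all nearly horizontal $e$, the function $e\cdot\gamma$ has only two critical points. Hence $m=2$ by Lemma~\ref{l:zeros}.
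\end{proof}

\begin{thebibliography}{CCMS24}
\bibitem[AL86]{AL} U. Abresch and J. Langer, \emph{The normalized curve shortening flow and homothetic solutions}, J. Differential Geom. 23 (1986), 175--196.
\bibitem[Alt91]{Al} S. Altschuler, \emph{Singularities of the curve shrinking flow for space curves}, J. Differential Geom. 34 (1991), 491--514.
\bibitem[Ang88]{An88} S. Angenent, \emph{The zero set of a solution of a parabolic equation}, J. Reine Angew. Math. 390 (1988), 79--96.
\bibitem[Ang91a]{An91a} S. Angenent, \emph{Parabolic equations for curves on surfaces II}, Ann. of Math. 133 (1991), 171--215.
\bibitem[Ang91b]{An91b} S. Angenent, \emph{On the formation of singularities in the curve shortening flow}, J. Differential Geom. 33 (1991), 601--633.
\bibitem[ADD+24]{A+} S. Angenent, E. P. Davis, E. DeCleene, P. Ellingson, Z. Feng, E. Gevorgyan, A. Lemmenes, A. Moon, T. J. Tommasi and Y. Zhou, \emph{Which shapes can appear in a curve shortening flow singularity?}, Nonlinearity 37 (2024), 125003.
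\bibitem[ASS26]{ASS} S. Angenent, N. Sesum and Q. Sun, \emph{No hairs form under planar curve shortening flow}, arXiv:2612.11679.
\bibitem[AV95]{AV} S. Angenent and J. J. L. Vel\'azquez, \emph{Asymptotic shape of cusp singularities in curve shortening}, Duke Math. J. 77 (1995), 71--110.
\bibitem[BS18]{BS} J. Baldauf and A. Sun, \emph{Sharp entropy bounds for plane curves and dynamics of the curve shortening flow}, arXiv:1808.03936.
\bibitem[CCMS24]{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024), 121--220.
\bibitem[CSSZ24]{CSSZ} K. Choi, D.-H. Seo, W.-B. Su and K.-W. Zhao, \emph{Uniqueness of tangent flows at infinity for finite-entropy shortening curves}, arXiv:2405.10664.
\bibitem[CS24]{CS} M. Coiculescu and R. Schwartz, \emph{The affine shape of a figure 8 under the curve shortening flow}, J. Differential Geom. 127 (2024), 945--968.
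\bibitem[FK92]{FK} S. Filippas and R. Kohn, \emph{Refined asymptotics for the blowup of $u_t-\Delta u=u^p$}, Comm. Pure Appl. Math. 45 (1992), 821--869.
\bibitem[GH86]{GH} M. Gage and R. Hamilton, \emph{The heat equation shrinking convex plane curves}, J. Differential Geom. 23 (1986), 69--96.
\bibitem[Gra87]{Gr87} M. Grayson, \emph{The heat equation shrinks embedded plane curves to round points}, J. Differential Geom. 26 (1987), 285--314.
\bibitem[Gra89]{Gr89} M. Grayson, \emph{The shape of a figure-eight under the curve shortening flow}, Invent. Math. 96 (1989), 177--180.
\bibitem[Hui90]{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
\bibitem[LM60]{LM} J.-L. Lions and B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. 8 (1960), 277--286.
\bibitem[Nev07]{Ne} A. Neves, \emph{Singularities of Lagrangian mean curvature flow: zero-Maslov class case}, Invent. Math. 168 (2007), 449--484.
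\bibitem[Oak94]{Oa} J. Oaks, \emph{Singularities and self-intersections of curves evolving on surfaces}, Indiana Univ. Math. J. 43 (1994), 959--981.
\bibitem[Sun25]{Su} Q. Sun, \emph{Singularities of curve shortening flow with convex projections}, arXiv:2510.14863.
\bibitem[Whi05]{Wh} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. 161 (2005), 1487--1519.
\end{thebibliography}
\end{document}
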